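\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\se}{\setminus}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rt}{Re}
\DeclareMathOperator{\I}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

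\title{\bf Uniqueness in recovering a penetrable obstacle together with its contents from acoustic far-field data at a fixed frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study inverse acoustic scattering by a penetrable obstacle which is filled with an inhomogeneous medium and contains impenetrable objects. We prove that the far-field pattern at one frequency determines the whole scatterer: the interface, the transmission coefficient, the refractive index, the embedded objects and their boundary conditions. The boundaries need only be Lipschitz, and the refractive index need only be bounded and measurable. The proof rests on a unique continuation theorem for Green operators of Schr\"odinger equations, which follows from a weighted a priori estimate for an infinite system of moments. The same theorem solves the local Calder\'on problem for bounded complex potentials in all dimensions $m\ge3$.
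\end{abstract}

\section{Introduction}

A time-harmonic acoustic wave is incident on a penetrable body. The material of the body is inhomogeneous, and impenetrable objects may be buried in it. We ask how much of this configuration is determined by the scattered waves at a single frequency.

Let $D\subset\R^3$ be the body and $D_b\Subset D$ the union of the buried objects. Both are bounded open sets with Lipschitz boundary, and $\R^3\se\ov{D_b}$ is connected. The refractive index $n\in L^\infty(\R^3\se\ov{D_b})$ satisfies $\I n\ge0$ and equals $1$ outside $D$. For a wave number $k>0$ and a direction $d\in\Sp^2$, the fields $u=e^{ikx\cdot d}+u^s$ and $v$ satisfy
\begin{align}
\Delta u+k^2u&=0&&\text{in }\R^3\se\ov D,\label{m1}\\
\Delta v+k^2nv&=0&&\text{in }D\se\ov{D_b},\\
u=v,\quad \pa_\nu u&=\lambda\pa_\nu v&&\text{on }\pa D,\\
\pa_\nu v+\beta v=0\ \text{ on }\G,\qquad v&=0&&\text{on }\pa D_b\se\G,\\
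\pa_{|x|}u^s-iku^s&=o(|x|^{-1})&&\text{as }|x|\to\infty.\label{m5}
\end{align}
Here $\nu$ is the exterior unit normal, $\lambda>0$ is the transmission coefficient, $\G$ is an open subset of $\pa D_b$, and $\beta\in L^\infty(\G)$ has $\I\beta\ge0$. This includes sound-soft, sound-hard, impedance and mixed objects. The far-field pattern $u^\infty$ is defined by
\[
u^s(x)=\frac{e^{ik|x|}}{4\pi|x|}\big(u^\infty(\hat x;d)+O(|x|^{-1})\big),\qquad \hat x=x/|x|.
\]
The \emph{inverse problem} is to find $D,\lambda,n,D_b,\G$ and $\beta$ from $u^\infty$ at one fixed $k$.

When $D_b=\emptyset$, uniqueness of the interface goes back to Isakov \cite{I90} and to Kirsch and Kress \cite{KK}. Uniqueness of $n$ for $\lambda=1$ comes from the work of Sylvester and Uhlmann \cite{SU}, Nachman \cite{Na} and Novikov \cite{No}. When $D_b\ne\emptyset$, Yang, Zhang and Zhang \cite[Section 2.3]{YZZ} proved that $u^\infty$ determines a $C^2$ obstacle $D$, whatever its contents. They assume that $\lambda$ is known and that either $\lambda\ne1$ or $|n-1|$ is bounded below near $\pa D$. The contents have been recovered under further hypotheses: the medium around $D_b$ is known \cite{KP}, the objects meet the medium only along planes \cite{Liu}, or data for an interval of frequencies are available and the medium lies in a special class \cite{LL}.

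The difficulty is that nothing is measured on $\pa D_b$. Even if $D_b$ is known, finding $n$ is a Calder\'on problem with local data. In the plane that problem was solved for sufficiently smooth potentials in \cite{IUY}. In higher dimensions the classical results restrict the geometry \cite{KSU,I07,KS} or concern the linearized problem \cite{DKSU}. There has been much progress in 2026. Uhlmann and Wang \cite{UW} recover a potential near a boundary point in three dimensions, under convexity, smoothness and support assumptions. A preprint of OpenAI \cite{OA} announces uniqueness for smooth metrics from one boundary patch at zero frequency. Chen, Jiang, Liu and Tao \cite{CJLT} recover smooth real potentials on a given manifold from data on the whole boundary. Analytic metrics and potentials are recovered from local data in \cite{CLLT}. The linearized local problem on analytic backgrounds is solved in \cite{BLU}, where the nonlinear local problem for potentials is described as open in dimensions at least three. None of these results covers local data for a potential that is merely bounded.

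In this paper we solve the inverse problem stated above with no further hypothesis. The far-field pattern determines $\lambda$, $n$, $D_b$, $\G$ and $\beta$, and it determines $D$ if $\lambda\ne1$ (Corollary \ref{cor:model}). If $\lambda=1$, then $D$ enters the equations only through $n$, so nothing else remains to be found. Any finite number of interfaces is allowed (Theorem \ref{thm:main}). The central result is Theorem \ref{thm:green}: if Green operators of two Schr\"odinger equations with bounded potentials agree on an open subset of a connected domain, then the potentials agree in the whole domain. It also gives uniqueness in the local Calder\'on problem for complex $L^\infty$ potentials, on any Lipschitz domain and from any boundary patch (Corollary \ref{cor:calderon}).

The method is as follows. Near a boundary point of the set where the Green operators agree, we continue solutions of the first equation as solutions of the second. We apply this continuation to solutions that vanish to order $l$ at a point $y$, and evaluate the result at $y$. The resulting moments satisfy a system in $(y,l)$ in which the potentials appear only through bounded coefficients. An a priori estimate with weights $r(y)^{-l}$ lets us shrink the radius $r(y)$ to zero near the boundary point. The moments then vanish there, and so does the difference of the potentials.

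Several ideas are borrowed. A local transmission problem in a small domain is the tool of \cite{YZZ}. Comparing two equations through point values of their solutions is the idea of the Poisson embedding \cite{LLS}, on which \cite{OA} is partly based. Green kernels and shrinking spheres are used in \cite{CJLT}. Our strategy belongs to this circle of ideas, although we use no result of these papers. Lemma \ref{lem:cont} uses the duality behind quantitative Runge approximation \cite{RS}. The estimate (\ref{pestov}) is a version, for a conformally flat metric, of the Guillemin--Kazhdan and Pestov energy identities of tensor tomography \cite{GK,PS}. Lemma \ref{lem:bdry} is a boundary determination in the manner of Kohn and Vogelius \cite{KV}.

Section \ref{sec2} treats the Schr\"odinger equation. Section \ref{sec3} applies the result to the inverse scattering problem.

\section{The local inverse problem for the Schr\"odinger equation}\label{sec2}

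In this section we work in $\R^m$, $m\ge3$, and potentials are complex valued. We write $B_\rho=B(0,\rho)$, $\|\cdot\|_X$ for the norm of $L^2(X)$, and $P_j=-\Delta+q_j$ for $j=1,2$.

\subsection{Green operators and a local transmission problem}

\begin{definition}
Let $\Om\subset\R^m$ be open and $q\in L^\infty_{\rm loc}(\Om)$. A \emph{Green operator} for $P=-\Delta+q$ is a continuous linear map $R:L^2_{\rm comp}(\Om)\to L^2_{\rm loc}(\Om)$ such that $PRf=f$ for all $f$ and $RP\varphi=\varphi$ for all $\varphi\in H^2_{\rm comp}(\Om)$. Green operators $R_1,R_2$ for $P_1,P_2$ \emph{agree on} an open set $U$ if $R_1f=R_2f$ in $U$ for all $f\in L^2_{\rm comp}(U)$.
\end{definition}

The transpose $R^t$ with respect to the pairing $\int uv$ is again a Green operator for $P$. If $R_1,R_2$ agree on $U$, so do $R_1^t,R_2^t$.

\begin{lemma}\label{lem:easy}
Let $R_1,R_2$ agree on $U\ne\emptyset$. Then $q_1=q_2$ in $U$. If moreover $q_1=q_2$ in a connected open set $U'\supset U$, then $R_1,R_2$ agree on $U'$.
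\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(U)$ we have $R_2P_1\varphi=\varphi$ in $U$. Applying $P_2$ gives $P_1\varphi=P_2\varphi$, which is the first claim. For $f\in L^2_{\rm comp}(U)$, the function $(R_1-R_2)f$ vanishes in $U'$ by unique continuation. So for $g\in L^2_{\rm comp}(U')$ the function $(R_1^t-R_2^t)g$ vanishes in $U$. By unique continuation it vanishes in $U'$.
\end{proof}

We need two standard estimates for solutions of $(-\Delta+q)u=0$ with $|q|\le1$ (see \cite{ARRV,LRL}). Their constants do not depend on $q$. First, let $X$ be a bounded connected open set, $X_0\subset X$ open and nonempty, and $X'\Subset X$. Then there is $\theta\in(0,1)$ with
\begin{equation}\label{uc1}
\|u\|_{X'}\le C\|u\|_{X_0}^\theta\|u\|_X^{1-\theta}.
\end{equation}
Second, for every $\rho>0$ and every $\theta\in(0,1)$ there is $\sigma>0$ with
\begin{equation}\label{uc2}
\|u\|_{B(z,\rho+\sigma)}\le C\|u\|_{B(z,\rho)}^\theta\|u\|_{B(z,2\rho)}^{1-\theta}.
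\end{equation}
To see that $\theta$ may be close to $1$, use the classical Carleman estimate with the weight $e^{\tau\phi(|x-z|)}$, where $\phi(s)=e^{-cs^2}$ and $c$ is large. For $\sigma<\rho/2$ and large $\tau$ it bounds the left side of (\ref{uc2}) by
\[
Ce^{\tau(\phi(\rho-\sigma)-\phi(\rho+\sigma))}\|u\|_{B(z,\rho)}+Ce^{-\tau(\phi(\rho+\sigma)-\phi(3\rho/2))}\|u\|_{B(z,2\rho)}.
\]
Choose $\sigma$ small and optimize in $\tau$.

Let $F$ be a M\"obius map with conformal factor $\gamma$. Transform solutions, sources and potentials by
\[
u\mapsto\gamma^{(m-2)/2}u\circ F,\qquad f\mapsto\gamma^{(m+2)/2}f\circ F,\qquad q\mapsto\gamma^2q\circ F.
\]
This preserves the equation $(-\Delta+q)u=f$, and hence Green operators and their agreement. Suppose that $R_1,R_2$ agree on a ball and that $x_0\in\Om$ is a boundary point of the ball. Map the ball onto a half-space and $x_0$ to $0$, restrict to a neighborhood of $0$, and dilate. For any prescribed $\vep_0\in(0,1]$ we arrive at the following situation:
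\begin{equation}\label{norm}
\ov{B_4}\subset\Om,\qquad R_1,R_2\text{ agree on }U=B_4\cap\{x_m>0\},\qquad |q_1|,|q_2|\le\vep_0\text{ in }B_4.
\end{equation}
Put $A_s=\{s\le|x|\le2s\}$.

\begin{lemma}\label{lem:cont}
Assume (\ref{norm}) and let $0<s\le1$. There is $s'\in(0,s/6)$, depending only on $s$ and $m$, such that for each $f\in L^2(A_s)$ there is a unique $v$ with
\[
P_2v=0\ \text{ in }B_{3s'},\qquad v=R_1f\ \text{ in }U\cap B_{3s'}.
\]
Moreover, $\|v\|_{B_{3s'}}\le C\|f\|$. The same holds with $(R_1,P_2)$ replaced by $(R_2^t,P_1)$.
\end{lemma}

\begin{proof}
Uniqueness follows from unique continuation. For existence let $\|f\|=1$, $X=\{s/2<|x|<3s\}$ and $X_0=X\cap U$. By (\ref{uc1}) there is $M=M(s,m)$ such that all solutions $u\in L^2(X)$ of $P_1u=0$ satisfy
\[
\|u\|_{A_s}\le C\big(2^{Mj}\|u\|_{X_0}+2^{-j}\|u\|_X\big),\qquad j=0,1,2,\dots.
\]
The Hahn--Banach theorem gives $f_j\in L^2(X_0)$ and $f_j'\in L^2(X)$ with
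\[
\|f_j\|\le C2^{Mj},\qquad\|f_j'\|\le C2^{-j},\qquad\int(f-f_j-f_j')u=0
\]
for all such $u$. Taking $u=R_1^tg$ with $g\in L^2(B_{s/2})$, we get $R_1f=R_1f_j+R_1f_j'$ in $B_{s/2}$.

Set $v_j=R_2f_j$. Then $P_2v_j=0$ in $B_{s/2}$ and $\|v_j\|_{B_{s/2}}\le C2^{Mj}$. In $U\cap B_{s/2}$ we have $v_j=R_1f_j=R_1f-R_1f_j'$. Apply (\ref{uc2}) to $v_{j+1}-v_j$ with $\rho=s/8$, $z=\rho e_m$ and $\theta>M/(M+1)$. This gives
\[
\|v_{j+1}-v_j\|_{B_\sigma}\le C2^{-j(\theta-M(1-\theta))}.
\]
So $v_j$ converges in $L^2(B_\sigma)$, and the limit has the required properties. The last assertion follows by symmetry.
\end{proof}

We now use Lemma \ref{lem:cont} twice to construct solutions of a local transmission problem. An inversion then moves all cut-off errors into a small ball. From now on $K=\ov{B(e_m,1)}$.

\begin{lemma}\label{lem:red}
Given $\eta\in(0,1/2)$ and $\vep>0$, there is $\vep_0=\vep_0(m,\eta,\vep)$ with the following property. If (\ref{norm}) holds, then there are a M\"obius change of variables $x\mapsto y$ taking $0$ to $2e_m$ and functions $q,q',b\in L^\infty(\R^m)$ such that:

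{\rm(i)} $|q|,|q'|\le\vep$, $\supp q\subset\ov{B_4}$, and $b$ is the transform of $q_1-q_2$ near $2e_m$;

{\rm(ii)} on the space $\cS$ of solutions of $(-\Delta+q)u=0$ in $\R^m$ there are linear maps $S$ and $E$ with
\begin{gather}
(-\Delta+q')Su=bu+Eu\quad\text{in }\R^m,\qquad \supp Su\subset K,\qquad\supp Eu\subset B_\eta,\label{S1}\\
\|Su\|_{H^2(\R^m)}\le C\|u\|_{B_4},\qquad\|Eu\|_{\R^m}\le C\|u\|_{B_\eta}.\label{S2}
\end{gather}
\end{lemma}

\begin{proof}
Let $s_1$ and $s_2$ be the radii $s'$ of Lemma \ref{lem:cont} for $s=1$ and $s=s_1$, respectively. Choose $0<\vartheta<s_2/4$ with $2\vartheta/(s_2/2-\vartheta)<\eta$, and put
\[
p=\vartheta e_m,\qquad y=-2\vartheta\frac{x-p}{|x-p|^2}.
\]
This map takes $0$ to $2e_m$ and $\{x_m\le0\}$ into $K$. It takes $\{|x-p|>\vartheta/2\}$ into $B_4$ and $\{|x|\ge s_2/2\}$ into $B_\eta$. Let $q$ and $q'$ be the transforms of $q_1\mathbf 1_{B_4\se B(p,\vartheta/2)}$ and $q_2\mathbf 1_{B_4}$. Since $\vartheta$ depends only on $m$ and $\eta$, we can choose $\vep_0$ so that $|q|,|q'|\le\vep$.

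We work in the variable $x$. There an element of $\cS$ becomes a solution $u$ of $P_1u=0$ in $B_4\se\ov{B(p,\vartheta/2)}$. Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\ov{B_1}$, and let $\chi_s=\chi(\cdot/s)$. Fix a smooth $\zeta$ that vanishes near $\ov{B(p,\vartheta/2)}$ and equals $1$ outside $B(p,3\vartheta/4)$. For $\varphi=\zeta\chi_1u$ we have
\[
P_1\varphi=f_0+f_1,\qquad\supp f_0\subset U\cap B_{s_2},\qquad f_1=[P_1,\chi_1]u\in L^2(A_1).
\]
Let $v$ be given by Lemma \ref{lem:cont} for $f=f_1$, and put $w=R_2f_0+v-\varphi$ in $B_{3s_1}$. Since $\varphi=R_1(f_0+f_1)$ and $q_1=q_2$ in $U$,
\[
w=0\ \text{ in }U\cap B_{3s_1},\qquad P_2w=(q_1-q_2)\varphi=(q_1-q_2)u\ \text{ in }B_{3s_1}.
\]
We claim that
\begin{equation}\label{wbound}
\|w\|_{B_{3s_1}}\le C\|u\|_{B_3\se B(p,\vartheta/2)},\qquad\|w\|_{A_{s_1}}\le C\|u\|_{B_3\se B_{s_2/2}}.
\end{equation}
The first bound follows from interior elliptic estimates, and so does the second for the terms $v$ and $\varphi$. For the term $R_2f_0$, let $g\in L^2(A_{s_1})$. Lemma \ref{lem:cont} gives a solution $v'$ of $P_1v'=0$ in $B_{3s_2}$ which equals $R_2^tg$ in $U\cap B_{3s_2}$ and has norm at most $C\|g\|$. Then
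\[
\int gR_2f_0=\int f_0v'=\int(P_1\varphi)\chi_{s_2}v'=\int\varphi\,[P_1,\chi_{s_2}]v'.
\]
The last integral is at most $C\|u\|_{A_{s_2}}\|g\|$ in modulus, which proves (\ref{wbound}).

Finally, let $Su$, $Eu$ and $b$ be the transforms of the function $\chi_{s_1}w$, the source $[P_2,\chi_{s_1}]w$ and the potential $\chi_{s_1}(q_1-q_2)$, all extended by zero. Then (\ref{S1}) holds, and (\ref{S2}) follows from (\ref{wbound}) and interior estimates.
\end{proof}

\subsection{Solutions with prescribed leading terms}

Repeated coordinate indices are summed from now on. Let $\cH_l$ be the space of homogeneous harmonic polynomials of degree $l$ in $w\in\R^m$, and let $\cH_{-1}=0$. Put
\[
\nu_l=2l+m-2,\qquad\langle Y,Y'\rangle=\nu_l\int_{\Sp^{m-1}}Y\ov{Y'},\qquad|Y|^2=\langle Y,Y\rangle\qquad(Y,Y'\in\cH_l).
\]
On $\cH_l$ define
\[
Z_i=\nu_lw_i-|w|^2\pa_{w_i},\qquad Z_i^*=\pa_{w_i},\qquad J_{ij}=w_i\pa_{w_j}-w_j\pa_{w_i}.
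\]
These operators map into $\cH_{l+1}$, $\cH_{l-1}$ and $\cH_l$, respectively, and $J_{ij}$ is skew-adjoint. Spherical harmonics of different degrees are orthogonal, so for $Y\in\cH_l$ and $Y'\in\cH_{l+1}$ both $\langle Z_iY,Y'\rangle$ and $\langle Y,Z_i^*Y'\rangle$ equal $\nu_l\nu_{l+1}\int w_iY\ov{Y'}$. Thus $Z_i^*$ is the adjoint of $Z_i$. We identify $\cH_l$ with its dual by the bilinear form $\nu_l\int YY'$. Then $Z_i$ is also the transpose of $Z_i^*$.

Direct differentiation gives, on $\cH_l$,
\begin{equation}\label{alg}
Z_i^*Z_j-Z_jZ_i^*=\nu_l\delta_{ij}-2J_{ij},\qquad Z_iZ_i^*=l(\nu_l-2).
\end{equation}
Also $Z_i^*Z_i^*=0$, so $Z_iZ_i=0$. By (\ref{alg}), $Z_i$ and $Z_i^*$ have norm at most $C(l+1)$ on $\cH_l$. Since $\sum_{i<j}|J_{ij}Y|^2=l(l+m-2)|Y|^2$, rotating $\xi$ onto a coordinate axis shows that
\begin{equation}\label{Jbound}
\sum_i|\xi_jJ_{ij}Y|^2\le\frac{\nu_l^2}{4}|\xi|^2|Y|^2,\qquad\xi\in\R^m.
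\end{equation}

The next lemma gives a substitute for the polynomials $Y(\cdot-y)$. Its main point is that (\ref{fr3}) involves only the degrees $l-1$ and $l$, and no derivative of $q$.

\begin{lemma}\label{lem:frame}
Let $\supp q\subset\ov{B_4}$ and $|q|\le\vep$, where $\vep$ is small in terms of $m$. There are subspaces $V_0\subset V_1\subset\dots\subset\cS$ with $\dim V_l\le C(l+1)^m$, and linear maps $p_l(y):\cH_l\to V_l$ that are Lipschitz in $y\in B_3$, such that
\begin{gather}
\|p_l(y)Y\|_{B(y,\rho)}\le C\rho^l|Y|\quad(0<\rho\le7),\qquad\big(p_l(y)Y\big)(y)=Y(0),\label{fr1}\\
\pa_{y_i}p_l=-p_{l-1}Z_i^*+p_lA_{l,i},\qquad|A_{l,i}(y)|\le C\vep\quad\text{for a.e. }y.\label{fr3}
\end{gather}
Here $A_{l,i}(y)$ is an operator on $\cH_l$, $p_{-1}=0$, and $C$ depends only on $m$.
\end{lemma}

\begin{proof}
Let $\Phi$ be the Newtonian kernel, so that $-\Delta\Phi=\delta_0$. Let $V_l$ consist of those $u\in\cS$ for which $u+\Phi*(qu)$ is a harmonic polynomial of degree at most $l$. For small $\vep$ the map $u\mapsto\Phi*(qu)$ is a contraction on $L^\infty(B_4)$. So $V_l$ is isomorphic to the space of these polynomials.

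Step 1. Assume that $q\in C_c^\infty(B_4)$. Fix $y\in B_3$, so that $B_4\subset B(y,7)$, and write $w=x-y$. Put
\[
[f]_l=\sup_{0<s\le7}s^{-l}\|f(y+s\,\cdot)\|_{L^2(\Sp^{m-1})},
\]
and let $f_j(s)$ be the component of $f(y+s\,\cdot)$ of spherical degree $j$. Let $f$ be supported in $B(y,7)$ with $[f]_l<\infty$. The expansion of $\Phi$ in spherical harmonics reads
\begin{equation}\label{newton}
(\Phi*f)_j(\rho)=\frac1{\nu_j}\int_0^\rho\Big(\frac s\rho\Big)^{j+m-2}f_j(s)\,s\,ds+\frac1{\nu_j}\int_\rho^7\Big(\frac\rho s\Big)^jf_j(s)\,s\,ds.
\end{equation}
For $j\le l+1$ let $T_jf\in\cH_j$ be the polynomial equal to $\nu_j^{-1}\int_0^7s^{1-j}f_j(s)\,ds$ on the unit sphere. Put $G_lf=\Phi*f-\sum_{j\le l}T_jf$.

In the formula for $(G_lf)_j(\rho)$, the factor multiplying $f_j(s)\,s\,ds$ has modulus at most $(\rho/s)^l$. For $j>l$ this is clear from (\ref{newton}). For $j\le l$ the factor vanishes if $s>\rho$ and is at most $(\rho/s)^j$ if $s<\rho$. By Minkowski's inequality, $[G_lf]_l\le25[f]_l$. So for $\vep\le1/50$ the equation
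\[
p=Y(w)-G_l(qp)
\]
has a unique solution with $[p]_l\le2\|Y\|_{L^2(\Sp^{m-1})}$. The right side extends $p$ to $\R^m$ as a smooth element of $V_l$. We call it $p_l(y)Y$.

The function $f=qp$ is smooth and $O(|w|^l)$. Hence the Taylor polynomial of $\Phi*f$ of degree $l+1$ at $y$ is harmonic. Dividing (\ref{newton}) by $\rho^j$ and letting $\rho\to0$, we see that its homogeneous parts are the $T_jf$. Therefore
\begin{equation}\label{taylor}
p_l(y)Y=Y(w)+(Q_lY)(w)+O(|w|^{l+2}),\qquad Q_lY=-T_{l+1}(qp),\qquad|Q_l|\le\frac{C\vep}{l+1}.
\end{equation}
The factor $1/(l+1)$ comes from $\nu_{l+1}^{-1}$. This proves (\ref{fr1}).

By (\ref{taylor}) and a dimension count, $V_l$ is the direct sum of the spaces $p_j(y)\cH_j$, $j\le l$. So an element of $V_l$ is determined by its Taylor polynomial of degree $l$ at $y$. Since $V_l$ does not depend on $y$, it follows that $p_l(y)$ is smooth in $y$ and that $\pa_{y_i}p_l(y)Y\in V_l$. Differentiating (\ref{taylor}) at fixed $x$, we find
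\[
\pa_{y_i}p_l(y)Y+p_{l-1}(y)Z_i^*Y=(Q_{l-1}Z_i^*-Z_i^*Q_l)Y+O(|w|^{l+1}).
\]
The left side lies in $V_l$. Hence (\ref{fr3}) holds with $A_{l,i}=Q_{l-1}Z_i^*-Z_i^*Q_l$, and this operator has norm at most $C\vep$.

Step 2. For general $q$, take potentials in $C_c^\infty(B_4)$ that are bounded by $\vep$ and converge to $q$ a.e. By the Neumann series, the corresponding isomorphisms from harmonic polynomials onto the spaces $V_l$ converge locally uniformly in $x$. In these coordinates the maps $p_l$ are, for each $l$, uniformly bounded by (\ref{fr1}) and uniformly Lipschitz by (\ref{fr3}). Along a diagonal subsequence, all $p_l$ converge uniformly and all $A_{l,i}$ converge weak-$*$. Both (\ref{fr1}) and (\ref{fr3}) pass to the limit.
\end{proof}

\subsection{A priori estimates for the system of moments}

Consider sequences $g=(g_l)_{l\ge0}$ of functions $g_l:B_3\to\cH_l$, with $g_{-1}=0$, and the operator
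\[
(Lg)_l=\Delta g_l+2Z\cdot\nabla g_{l-1}.
\]
A sequence is called \emph{finite} if only finitely many terms are nonzero. For real $\psi\in C^\infty(\ov{B_3})$ and real numbers $\sigma_l$ put
\begin{gather*}
r=e^{-\psi},\qquad\Lambda=\max_{1\le j\le4}|\nabla^j\psi|^{1/j},\qquad M_l=\frac{l+1}r,\qquad(Mg)_l=M_lg_l,\\
W_0=1,\qquad W_l=\exp(l\psi+\sigma_0+\dots+\sigma_{l-1}),\qquad\|g\|_W^2=\sum_l\|W_lg_l\|_{B_3}^2.
\end{gather*}
We assume that, for some constants $\mu>0$ and $\delta\ge0$,
\begin{gather}
\nabla^2\psi\ge\mu I,\qquad r\Lambda^3\le c_0\mu\qquad\text{in }B_3,\label{H1}\\
\delta\Lambda^2\le c_0\mu\quad\text{in }B_3,\qquad|\sigma_l|\le\delta,\qquad|\sigma_l-\sigma_{l-1}|\le\frac{2\delta}{l+1}.\label{H2}
\end{gather}
Since $\Lambda^2\ge\mu$, these conditions imply $r\Lambda\le c_0$ and $\delta\le c_0$. For $c_0\le1$ they also imply $M_l\ge1/r\ge\sqrt\mu$.

\begin{theorem}\label{thm:carl}
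There is $c_0=c_0(m)\in(0,1/2)$ such that the following holds under (\ref{H1}) and (\ref{H2}). Let $g$ be a finite sequence of $H^1$ functions supported in $K$. Suppose that $Lg=F+\dive F'$, where $F$ and $F'$ are finite sequences in $L^2(B_3)$ and $F'$ is supported in $K$. Then
\begin{equation}\label{carl}
\|Mg\|_W+\|\nabla g\|_W\le C_\mu\big(\|F\|_W+\|MF'\|_W\big),
\end{equation}
where $C_\mu$ depends only on $m$ and $\mu$.
\end{theorem}

\begin{proof}
In this proof $C$ depends only on $m$, and $(\cdot,\cdot)$ is the $L^2$ inner product. Write $\nabla_t^\pm=\nabla\pm t\nabla\psi$, with components $\pa^\pm_{t,i}$, and $\Delta_t^\pm=\nabla_t^\pm\cdot\nabla_t^\pm$. The adjoint of $\pa^-_{t,i}$ is $-\pa^+_{t,i}$. Subscripts $i,j$ on weights denote derivatives.

Step 1. We first estimate a single degree. Let $u\in C_c^\infty(B_3;\cH_l)$, $\phi=(l+1)\psi$ and $\pa_i^\pm=\pa_i\pm\phi_i$. By (\ref{alg}),
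\[
\|Z_j\pa_j^-u\|^2=\nu_l\|\nabla^-_{l+1}u\|^2-2(\pa_i^-u,J_{ij}\pa_j^-u)+(\pa_i^-Z_j^*u,\pa_j^-Z_i^*u).
\]
We integrate by parts in each term. Using $J_{ij}=-J_{ji}=-J_{ij}^*$ and $[\pa_j^-,\pa_i^+]=2\phi_{ij}$, we get
\begin{align*}
\|\nabla^-_{l+1}u\|^2&=\|\nabla u\|^2+\int(|\nabla\phi|^2+\Delta\phi)|u|^2,\\
-2(\pa_i^-u,J_{ij}\pa_j^-u)&=4\Rt(\pa_iu,\phi_jJ_{ij}u),\\
(\pa_i^-Z_j^*u,\pa_j^-Z_i^*u)&=\|Z_i^*\pa_i^+u\|^2+2\int\phi_{ij}\langle Z_j^*u,Z_i^*u\rangle.
\end{align*}
Let $\nabla^\sharp u$ have components $\pa_iu+2\nu_l^{-1}\phi_jJ_{ij}u$. Completing the square gives
\begin{align*}
\|Z\cdot\nabla^-_{l+1}u\|^2-\|Z^*\cdot\nabla^+_{l+1}u\|^2
={}&\nu_l\|\nabla^\sharp u\|^2+\int\Big(\nu_l|\nabla\phi|^2|u|^2-\frac4{\nu_l}\sum_i|\phi_jJ_{ij}u|^2\Big)\\
&+\int\big(\nu_l\Delta\phi\,|u|^2+2\phi_{ij}\langle Z_j^*u,Z_i^*u\rangle\big).
\end{align*}
The first integral is nonnegative by (\ref{Jbound}). By (\ref{H1}) and (\ref{alg}), the second is at least $\mu(l+1)\big(m\nu_l+2l(\nu_l-2)\big)\|u\|^2\ge\mu(l+1)^3\|u\|^2$. Thus
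\begin{equation}\label{pestov}
\|Z\cdot\nabla^-_{l+1}u\|^2-\|Z^*\cdot\nabla^+_{l+1}u\|^2\ge\int\cE_l(u),\qquad\cE_l(u):=(l+1)|\nabla^\sharp u|^2+\mu(l+1)^3|u|^2.
\end{equation}
By (\ref{Jbound}) we also have $|\nabla u-\nabla^\sharp u|\le(l+1)\Lambda|u|$. Hence
\begin{equation}\label{KE}
\cK_l(u):=(l+1)|\nabla u|^2+(l+1)^3\Lambda^2|u|^2\le C\mu^{-1}\Lambda^2\cE_l(u).
\end{equation}

Step 2. Let $g$ be a finite sequence in $C_c^\infty(B_3)$. Put
\[
u_l=W_{l+1}g_l,\qquad v_l=W_lg_l=e^{-\sigma_l}ru_l,\qquad\kappa_0=1,\qquad\kappa_l=e^{\sigma_{l-1}-\sigma_l}\quad(l\ge1).
\]
We compare
\[
F_l^-=W_l(Lg)_l=\Delta_l^-v_l+2Z\cdot\nabla_l^-u_{l-1}\qquad\text{with}\qquad F_l^+=\Delta_l^+v_l-2\kappa_{l+1}Z^*\cdot\nabla^+_{l+2}u_{l+1}.
\]
Since $Z^*$ vanishes on $\cH_0$, we have $\sum_l(\|F_l^-\|^2-\|F_l^+\|^2)=I_1+I_2+I_3$, where
\begin{align*}
I_1&=\sum_l\big(\|\Delta_l^-v_l\|^2-\|\Delta_l^+v_l\|^2\big),\\
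I_2&=4\sum_l\big(\|Z\cdot\nabla^-_{l+1}u_l\|^2-\kappa_l^2\|Z^*\cdot\nabla^+_{l+1}u_l\|^2\big),\\
I_3&=4\Rt\sum_{l\ge1}\big[(\Delta_l^-v_l,Z\cdot\nabla_l^-u_{l-1})+\kappa_l(Z^*\cdot\nabla^+_{l+1}u_l,\Delta^+_{l-1}v_{l-1})\big].
\end{align*}
Abbreviate $\cE_l=\cE_l(u_l)$ and $\cK_l=\cK_l(u_l)$.

By the usual commutator identity for the Laplacian, the $l$-th term of $I_1$ equals
\[
\int\big(8l\psi_{ij}\langle\pa_iv_l,\pa_jv_l\rangle+8l^3\psi_{ij}\psi_i\psi_j|v_l|^2-2l(\Delta^2\psi)|v_l|^2\big).
\]
As $\psi$ is convex and $r\Lambda\le1$, we obtain $I_1\ge-C\sum_l\int r\Lambda\,\cK_l$.

Next, $|\kappa_l^2-1|\le C\delta/(l+1)$ and $|Z^*\cdot\nabla^+_{l+1}u_l|^2\le C(l+1)\cK_l$. So (\ref{pestov}) gives
\[
I_2\ge4\sum_l\int\cE_l-C\delta\sum_l\int\cK_l.
\]

For $I_3$, note that $\kappa_lv_{l-1}=e^{-\sigma_l}ru_{l-1}$, $\nabla_t^-(ru)=r\nabla^-_{t+1}u$ and $\nabla_t^+(ru)=r\nabla^+_{t-1}u$. Moving all derivatives onto $u_{l-1}$, we find
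\[
I_3=4\Rt\sum_{l\ge1}e^{-\sigma_l}(Z_i^*u_l,\,r\mathcal B_{l,i}u_{l-1}),\qquad\mathcal B_{l,i}=\Delta_l^+\pa^-_{l,i}-\pa^-_{l+2,i}\Delta^+_{l-2}.
\]
The third-order terms cancel, and
\begin{align*}
\mathcal B_{l,i}&=[\Delta_l^+,\pa^-_{l,i}]+2\psi_i\Delta_l^++\pa^-_{l+2,i}(\Delta_l^+-\Delta^+_{l-2})\\
&=-4l\psi_{ij}\pa^+_{l,j}-2l\Delta\psi_i+2\psi_i\Delta_l^++\pa^-_{l+2,i}\big(4\nabla\psi\cdot\nabla+4(l-1)|\nabla\psi|^2+2\Delta\psi\big).
\end{align*}
So $\mathcal B_{l,i}=\sum_{|\alpha|\le2}b_\alpha\pa^\alpha$ with $|b_\alpha|\le C\Lambda(l\Lambda)^{2-|\alpha|}$, and $|\nabla b_\alpha|\le C\Lambda^2$ for $|\alpha|=2$. Integrate the second-order terms by parts once and use $|\nabla r|\le r\Lambda$. This gives
\[
|I_3|\le C\sum_{l\ge1}\int lr\Lambda\big(|\nabla u_l|+l\Lambda|u_l|\big)\big(|\nabla u_{l-1}|+l\Lambda|u_{l-1}|\big)\le C\sum_l\int r\Lambda\,\cK_l.
\]

By (\ref{KE}), (\ref{H1}) and (\ref{H2}), we have $(r\Lambda+\delta)\cK_l\le Cc_0\cE_l$. For small $c_0$ we conclude that $\|Lg\|_W^2\ge\sum_l\int\cE_l$. Moreover,
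\[
|M_lW_lg_l|\le C(l+1)|u_l|,\qquad|W_l\nabla g_l|\le Cr|\nabla^\sharp u_l|+C(l+1)r\Lambda|u_l|,
\]
where $r\le\mu^{-1/2}$ and $r\Lambda\le1$. Therefore
\begin{equation}\label{carl0}
\|Mg\|_W+\|\nabla g\|_W\le C\mu^{-1/2}\|Lg\|_W.
\end{equation}
By density, this holds for all finite sequences in $H^2_{\rm comp}(B_3)$.

Step 3. Let $g,F,F'$ be as in the theorem. Let $h_l\in H_0^1(B_3;\cH_l)$ solve $\Delta h_l-M_l^2h_l=\dive F_l'$. Test this equation with $W_{l+1}^2h_l$. Since $|\nabla W_{l+1}|\le c_0M_lW_{l+1}$ and $c_0<1/2$, we get
\[
\|W_{l+1}\nabla h_l\|+\|W_{l+1}M_lh_l\|\le C\|W_{l+1}F_l'\|.
\]
As $(l+1)W_{l+1}=e^{\sigma_l}M_lW_l$, it follows that
\begin{equation}\label{hb}
\|M\nabla h\|_W+\|M^2h\|_W\le C\|MF'\|_W.
\end{equation}
Fix $\chi\in C_c^\infty(B_3)$ equal to $1$ near $K$. Then
\[
L(g-\chi h)=F-\chi M^2h-[\Delta,\chi]h-2Z\cdot\nabla(\chi h).
\]
By (\ref{hb}) and $M_l\ge\sqrt\mu$, the right side has norm at most $\|F\|_W+C_\mu\|MF'\|_W$. In particular, $g-\chi h$ is a finite sequence in $H^2_{\rm comp}(B_3)$. Applying (\ref{carl0}) to it, and (\ref{hb}) to $\chi h$, gives (\ref{carl}).
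\end{proof}

\subsection{Uniqueness of the potential}

\begin{proposition}\label{prop:key}
There are $\eta\in(0,1/2)$ and $\vep>0$, depending only on $m$, with the following property. If $q,q',b\in L^\infty(\R^m)$, $|q|,|q'|\le\vep$, $\supp q\subset\ov{B_4}$, and there are linear maps $S,E$ on $\cS$ satisfying (\ref{S1}) and (\ref{S2}), then $b=0$ a.e.\ in $B_3\cap\{y_m>1\}$.
\end{proposition}

\begin{proof}
Step 1. We derive the system of moments. For $y\in B_3$ define $g_l(y)$, $g_{l,i}(y)$ and $E_l(y)$ in $\cH_l^*=\cH_l$ as the functionals
\[
Y\mapsto(Su)(y),\qquad Y\mapsto(\pa_iSu)(y),\qquad Y\mapsto(Eu)(y),\qquad\text{where }u=p_l(y)Y.
\]
Since $V_l$ is finite dimensional, these are defined for a.e.\ $y$. The functions $g_l$ and $g_{l,i}$ are in $H^1$ and are supported in $K$, and $E_l$ is supported in $B_\eta$.

Expand $p_l(y)Y$ in a basis of $V_l$ that is orthonormal in $L^2(B_4)$. By (\ref{S2}), (\ref{fr1}) and the inclusion $B_4\subset B(y,7)$,
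\begin{equation}\label{growth}
\|g_l\|+\|g_{l,i}\|\le C(l+1)^{m/2}7^l.
\end{equation}
Next use a basis that is orthonormal in $L^2(B_\eta)$. Since $B_\eta\subset B(y,2\eta)$ for $y\in B_\eta$, we get in the same way
\begin{equation}\label{Egrowth}
\|E_l\|\le C(l+1)^{m/2}(2\eta)^l.
\end{equation}

Let $A_i$ act on the $l$-th term of a sequence by the transpose of $A_{l,i}$, and let $(Z_ig)_l=Z_ig_{l-1}$. The product rule and (\ref{fr3}) give
\[
g_{l,i}=\big((\pa_i+Z_i-A_i)g\big)_l.
\]
In particular, $\|\nabla g_l\|\le C(l+1)^{m/2+1}7^l$. Differentiating once more, and using (\ref{S1}) and the second identity in (\ref{fr1}), we obtain
\[
(\pa_i+Z_i-A_i)(\pa_i+Z_i-A_i)g=q'g-\mathbf b-\mathbf E.
\]
Here $\mathbf E=(E_l)$, $\mathbf b_0$ is a nonzero constant multiple of $b$, and $\mathbf b_l=0$ for $l\ge1$. Since $Z_iZ_i=0$, this reads
\begin{equation}\label{chain}
Lg=\dive(Ag)+\mathcal Rg-\mathbf b-\mathbf E,\qquad\mathcal Rg=A\cdot\nabla g+(Z\cdot A+A\cdot Z-A\cdot A+q')g.
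\end{equation}
For weights satisfying (\ref{H1}) and (\ref{H2}), and for every finite sequence $h$ in $H^1$,
\begin{equation}\label{pert}
\|\mathcal Rh\|_W+\|MAh\|_W\le C_\mu\vep\big(\|Mh\|_W+\|\nabla h\|_W\big).
\end{equation}

Step 2. We choose the weights and the constants. Let $0<\mu,\rho_0<1$ and $\tau_0=\log(10/\rho_0)$. For $\tau\ge-\tau_0$ put
\[
\psi_\tau(y)=\frac\mu2|y|^2-\log\rho_0+f_\tau(y),\qquad
f_\tau(y)=\begin{cases}\tau,&\tau\le0,\\ \int_0^\tau e^{t(y_m-1)}\,dt,&\tau\ge0,\end{cases}
\]
and $r_\tau=e^{-\psi_\tau}$. Then $\nabla^2\psi_\tau\ge\mu I$.

For $\tau\le0$ we have $r_\tau\le10$ and $\Lambda\le C\sqrt\mu$. Fix $\mu$ so small that (\ref{H1}) holds for these $\tau$ and that $r_{-\tau_0}\ge8$ in $B_3$.

For $\tau\ge0$, view $f_\tau^{j+1}$ as an integral over $[0,\tau]^{j+1}$ and restrict it to the simplex $t_0+\dots+t_j\le\tau$. This gives
\[
|\nabla^jf_\tau|=\int_0^\tau t^je^{t(y_m-1)}\,dt\le j!\,f_\tau^{j+1}.
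\]
Hence $\Lambda\le C(1+f_\tau)^2$ and $r_\tau\Lambda^3\le C\rho_0e^{-f_\tau}(1+f_\tau)^6\le C\rho_0$. Fix $\rho_0$ so small that (\ref{H1}) holds for these $\tau$ too.

Set $\eta=\rho_0e^{-3}/8$. Since $f_\tau\le2$ in $B_{1/2}$,
\begin{equation}\label{reta}
r_\tau\ge8\eta\quad\text{in }B_\eta\qquad\text{for all }\tau\ge-\tau_0.
\end{equation}
Finally, fix $\vep$ so small that Lemma \ref{lem:frame} applies and that $\vep$ times the product of the constants $C_\mu$ in (\ref{carl}) and (\ref{pert}) is at most $1/2$.

Step 3. We shrink the radius. Define
\[
\Theta(\tau)=\limsup_{l\to\infty}\frac1l\log\big(\|e^{l\psi_\tau}g_l\|+\|e^{l\psi_\tau}\nabla g_l\|\big)\in[-\infty,\infty).
\]
By Step 1, $\Theta(-\tau_0)\le\log(7/8)<0$. Also,
\begin{equation}\label{lip}
\Theta(\tau)\le\Theta(\tau')+\sup_{B_3}|\psi_\tau-\psi_{\tau'}|.
\end{equation}
We claim that there is $C_1$, independent of $\tau$, such that
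\begin{equation}\label{claim}
\Theta(\tau)\le0\quad\Longrightarrow\quad\Theta(\tau)<0\ \text{ and }\ \|g_0/r_\tau\|\le C_1.
\end{equation}

Suppose that $\Theta(\tau)\le0$, and take $\psi=\psi_\tau$. Choose $\delta>0$ with $\delta\Lambda^2\le c_0\mu$ in $B_3$. For an integer $N\ge1$ put
\[
\sigma_l=\delta\,\frac{N-l}{N+l}.
\]
Then (\ref{H2}) holds. Since $\sigma_l\to-\delta$, the numbers $\|W_lg_l\|+\|W_l\nabla g_l\|$ decay exponentially in $l$.

Let $h$ be obtained from $g$ by deleting the terms with $l>l_0$. Then $h$ satisfies (\ref{chain}) in the degrees $l\le l_0$. The only other nonzero term of $Lh$ is $(Lh)_{l_0+1}=2Z\cdot\nabla g_{l_0}$, and its weighted norm tends to zero as $l_0\to\infty$. Apply Theorem \ref{thm:carl} to $h$, absorb the terms in (\ref{pert}), and let $l_0\to\infty$. We obtain
\[
\|Mg\|_W+\|\nabla g\|_W\le2C_\mu\big(\|\mathbf b_0\|_{B_3}+\|\mathbf E\|_W\big).
\]
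By (\ref{reta}) and $e^\delta\le2$, we have $W_l\le(4\eta)^{-l}$ in $B_\eta$. So by (\ref{Egrowth}) the right side is bounded by a constant $C_1$ independent of $\tau$, $\delta$ and $N$. The term $l=0$ gives $\|g_0/r_\tau\|\le C_1$. As $N\to\infty$ we have $W_l\to e^{l(\psi_\tau+\delta)}$ for each $l$. It follows that $\Theta(\tau)\le-\delta$, and (\ref{claim}) is proved.

By (\ref{lip}) and (\ref{claim}), the set $\{\Theta\le0\}=\{\Theta<0\}$ is both closed and open in $[-\tau_0,\infty)$. It contains $-\tau_0$, so it is the whole interval. Thus $\|g_0/r_\tau\|\le C_1$ for all $\tau$. But $r_\tau(y)\to0$ as $\tau\to\infty$ whenever $y_m>1$. Hence $g_0=0$ in $B_3\cap\{y_m>1\}$. The equation of degree $0$ in (\ref{chain}) involves only $g_0$, $\mathbf b_0$ and $E_0$, and $E_0$ vanishes in this set. So $b=0$ there.
\end{proof}

\begin{theorem}\label{thm:green}
Let $\Om\subset\R^m$, $m\ge3$, be open and connected, and let $q_1,q_2\in L^\infty_{\rm loc}(\Om)$. Suppose that Green operators $R_1,R_2$ for $-\Delta+q_1$ and $-\Delta+q_2$ agree on a nonempty open subset of $\Om$. Then $q_1=q_2$ a.e.\ in $\Om$ and $R_1=R_2$.
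\end{theorem}

\begin{proof}
Suppose that $R_1,R_2$ agree on a ball $B(z,\rho)\Subset\Om$, and let $x_0\in\pa B(z,\rho)$. Take $\eta,\vep$ from Proposition \ref{prop:key} and then $\vep_0$ from Lemma \ref{lem:red}. After the normalization (\ref{norm}), these two results show that $q_1=q_2$ near $x_0$. By compactness and Lemma \ref{lem:easy}, $R_1,R_2$ agree on a larger concentric ball. Consequently they agree on every ball in $\Om$ with center $z$.

The set of points near which $R_1,R_2$ agree is therefore open and closed in $\Om$, so it is all of $\Om$. Lemma \ref{lem:easy} now gives $q_1=q_2$ in $\Om$, and then $R_1=R_2$.
\end{proof}

\begin{corollary}\label{cor:calderon}
Let $\Om\subset\R^m$, $m\ge3$, be a bounded connected Lipschitz domain and $\G\subset\pa\Om$ a nonempty open set. Let $q_1,q_2\in L^\infty(\Om)$ be such that $0$ is not a Dirichlet eigenvalue of $P_1$ or $P_2$, and let $\mathcal N_1,\mathcal N_2$ be the Dirichlet-to-Neumann maps. If $\mathcal N_1f=\mathcal N_2f$ on $\G$ for all $f\in H^{1/2}(\pa\Om)$ supported in $\G$, then $q_1=q_2$ a.e.\ in $\Om$.
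\end{corollary}

\begin{proof}
Take a ball $B$ centered on $\G$ with $\ov B\cap\pa\Om\subset\G$. Put $\Om'=\Om\cup B$ and $U=B\se\ov\Om$, and extend both potentials by a constant $t$ in $U$.

For large $t$, both Dirichlet problems in $\Om'$ are uniquely solvable. Otherwise, for one $j$ and a sequence $t\to\infty$, there are null solutions $u_t$ with $\|u_t\|_{\Om'}=1$. They satisfy $\|\nabla u_t\|_{\Om'}^2+t\|u_t\|_U^2\le C$. So a subsequence converges in $L^2$ to a nonzero solution of $P_ju=0$ in $H^1_0(\Om)$, which is excluded.

The two solution operators are Green operators $R_1,R_2$ in $\Om'$. Let $f\in L^2_{\rm comp}(U)$. Inside $\Om$, replace $R_1f$ by the solution of $P_2u=0$ with the same trace. Functions in $H_0^1(\Om')$ have traces on $\pa\Om$ supported in $\G$, so by hypothesis the new function is $R_2f$. Thus $R_1,R_2$ agree on $U$, and Theorem \ref{thm:green} applies.
\end{proof}

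\section{The inverse acoustic scattering problem}\label{sec3}

We return to $\R^3$. Theorem \ref{thm:green} recovers the refractive index up to the first interface or embedded object. We show that this boundary is determined, and that an interface can be removed once it has been found.

\subsection{The direct problem}

\begin{definition}
A \emph{scatterer} consists of $D_b,\G,\beta$ as in the introduction and two functions $a,n$ on $\R^3\se\ov{D_b}$, both equal to $1$ outside a bounded set. The function $n$ is in $L^\infty$ and has $\I n\ge0$. The function $a$ is positive and locally constant off a set $\Sigma\subset\R^3\se\ov{D_b}$. This set is a finite union of disjoint compact connected Lipschitz surfaces without boundary, called \emph{interfaces}, and $a$ takes different values on the two sides of each. The total field satisfies
\[
\dive(a\nabla u)+k^2anu=0\ \text{ in }\R^3\se\ov{D_b},\qquad\pa_\nu u+\beta u=0\ \text{ on }\G,\qquad u=0\ \text{ on }\pa D_b\se\G,
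\]
and $u-e^{ikx\cdot d}$ satisfies (\ref{m5}).
\end{definition}

The problem (\ref{m1})--(\ref{m5}) is the case where $a=\lambda$ in $D\se\ov{D_b}$ and $a=1$ outside $D$.

Fix concentric balls $B'\Subset B$ such that $\ov{D_b}$, $\Sigma$ and $\supp(n-1)$ lie in $B'$ for the scatterers considered. Put $\Om=B\se\ov{D_b}$, $X=B\se\ov{B'}$ and
\begin{gather*}
\cV=\{u\in H^1(\Om):u=0\text{ a.e.\ on }\pa D_b\se\G\},\\
\fa(u,w)=\int_\Om a(\nabla u\cdot\nabla w-k^2nuw)-\int_\G a\beta uw-\int_{\pa B}(Tu)w,
\end{gather*}
where $T$ is the Dirichlet-to-Neumann map of the exterior radiating problem.

The form $\fa$ is a compact perturbation of a coercive one. A solution of the homogeneous problem vanishes in $X$ by Rellich's lemma, since $\I n\ge0$ and $\I\beta\ge0$ (see \cite{CK}). It then vanishes in $\Om$ by unique continuation. Indeed, a solution that is zero on one side of an interface has zero Cauchy data there, and so solves $\Delta u+k^2nu=0$ across it. Hence for each $f\in\cV^*$ there is a unique $Rf\in\cV$ with $\fa(Rf,w)=f(w)$ for all $w\in\cV$, and $R$ is bounded. On any open subset of $\Om\se\Sigma$ where $a=1$, it restricts to a Green operator for $-\Delta-k^2n$.

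Now consider two scatterers, indexed by $j=1,2$. Suppose that $R_1,R_2$ agree on an open set $O\subset\Om_1\cap\Om_2$. Since $L^2_{\rm comp}(O)$ is dense in $H^1(O)^*$, we then have
\begin{equation}\label{dens}
R_1f=R_2f\ \text{ in }O\quad\text{whenever }f(w)=\ell(w|_O)\text{ for some }\ell\in H^1(O)^*.
\end{equation}

\subsection{Determining the interfaces and the embedded objects}

Let $N\Subset B$ be a coordinate cylinder, divided by a Lipschitz graph $\gamma$ into two Lipschitz domains $N^+$ and $N^-$. Consider a scatterer with $N^+\subset\Om$ and $a=1$ in $N^+$. We say that it has \emph{type} $\alpha$ in $N$ in the following three cases:
\begin{itemize}
\item $0<\alpha<\infty$, if $N\subset\Om$ and $a=\alpha$ in $N^-$;
\item $\alpha=0$, if $N^-\subset D_b$ and $\gamma\subset\G$;
\item $\alpha=\infty$, if $N^-\subset D_b$ and $\gamma\cap\G=\emptyset$.
\end{itemize}

\begin{lemma}\label{lem:bdry}
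If two scatterers have types $\alpha_1,\alpha_2$ in $N$ and $R_1,R_2$ agree on $N^+$, then $\alpha_1=\alpha_2$.
\end{lemma}

\begin{proof}
Suppose that $\alpha_1<\alpha_2$, so that $\alpha_1$ is finite. Fix $x_0\in\gamma$ and real cut-off functions $\chi\in C_c^\infty(N)$ and $\phi\in C_c^\infty(B_1)$, equal to $1$ near $x_0$ and in $B_{1/2}$, respectively. For small $h>0$, let $\phi_h\in H_0^1(N)$ equal $h^{-1/2}\phi((x-x_0)/h)$ in $N^+$ and be harmonic in $N^-$. By Dirichlet's principle, $\phi_h$ is bounded in $H^1(N)$, and it tends weakly to $0$ as $h\to0$. By scaling, the trace embedding $H^1(N^-)\to L^4(\gamma)$ and Poincar\'e's inequality,
\begin{equation}\label{low}
\|\phi_h\|_{L^4(\gamma)}\ge c,\qquad\|\nabla\phi_h\|_{N^-}\ge c
\end{equation}
with $c>0$ independent of $h$.

For $w\in H^1(N^+)$ let $\tilde w\in H_0^1(N)$ be any extension of $\chi w$, and put
\[
f_h(w)=\int_{N^+}\nabla\phi_h\cdot\nabla\tilde w+\alpha_1\int_{N^-}\nabla\phi_h\cdot\nabla\tilde w.
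\]
This does not depend on the extension, because $\phi_h$ is harmonic in $N^-$. The functionals $f_h$ tend weakly to $0$ in $H^1(N^+)^*$.

We have $\chi\phi_h\in\cV_1$. The difference $\fa_1(\chi\phi_h,w)-f_h(w)$ consists of the term $\int_{N\cap\Om_1}a_1\nabla\chi\cdot(\phi_h\nabla w-w\nabla\phi_h)$ and the terms containing $n_1$ and $\beta_1$. By Rellich's compactness theorem and the compactness of the trace in $L^2$, these tend to $0$ in $\cV_1^*$. So $R_1f_h-\chi\phi_h\to0$ in $\cV_1$.

Put $u_h=R_2f_h$, which tends weakly to $0$ in $\cV_2$. In $N^+$ we have $\chi\phi_h=\phi_h$ for small $h$. Hence (\ref{dens}) gives
\begin{equation}\label{close}
\chi u_h-\phi_h\to0\quad\text{in }H^1(N^+).
\end{equation}
If $\alpha_2=\infty$, then $u_h=0$ on $\gamma$, and (\ref{close}) contradicts (\ref{low}).

If $\alpha_2<\infty$, we use the equation $\fa_2(u_h,\chi\phi_h)=f_h(\chi\phi_h)$. By the same compactness it gives
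\[
\int_{N^+}\nabla(\chi u_h)\cdot\nabla\phi_h+\alpha_2\int_{N^-}\nabla(\chi u_h)\cdot\nabla\phi_h=\|\nabla\phi_h\|_{N^+}^2+\alpha_1\|\nabla\phi_h\|_{N^-}^2+o(1).
\]
By (\ref{close}) and the harmonicity of $\phi_h$ in $N^-$, we may replace $\chi u_h$ by $\phi_h$ in both integrals, with an error $o(1)$. Thus $(\alpha_2-\alpha_1)\|\nabla\phi_h\|^2_{N^-}\to0$, which again contradicts (\ref{low}).
\end{proof}

\subsection{Uniqueness of the inverse problem}

\begin{theorem}\label{thm:main}
Fix $k>0$. Let $u_1^\infty,u_2^\infty$ be the far-field patterns of two scatterers $(D_{b,j},\G_j,\beta_j,a_j,n_j)$, $j=1,2$. Assume that $u_1^\infty(\hat x;d)=u_2^\infty(\hat x;d)$ for all $\hat x$ in one nonempty open subset of $\Sp^2$ and all $d$ in another. Then $D_{b,1}=D_{b,2}$, and $a_1=a_2$ and $n_1=n_2$ a.e. Moreover, $\G_1=\G_2$ up to a set of surface measure zero, and $\beta_1=\beta_2$ a.e.\ on this set.
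\end{theorem}

\begin{proof}
The far-field patterns are analytic in each variable, so they agree for all $\hat x$ and $d$. By Rellich's lemma, the scattered fields of each plane wave agree outside $B'$. The free radiating field of a source $f\in L^2_{\rm comp}(X)$ solves the Helmholtz equation near $\ov{B'}$. It is therefore a limit in $H^1(B')$ of linear combinations of plane waves \cite{CK}. It follows that $R_1,R_2$ agree on $X$. We show, by induction on the total number of interfaces, that agreement on $X$ implies the conclusion.

Step 1. Let $O_j$ be the component of $\Om_j\se\Sigma_j$ containing $X$, and let $O$ be the component of $O_1\cap O_2$ containing $X$. Since $a_j=1$ in $O_j$, Theorem \ref{thm:green} shows that $n_1=n_2$ in $O$ and that $R_1,R_2$ agree on $O$. We claim that $O_1=O_2=O$.

Near each point of $B\cap\pa O_j$, the set $O_j$ is one side of a Lipschitz graph. So $B\cap\pa O_j$ is a union of interfaces and of components of $\pa D_{b,j}$. The points of $\Sigma_j$, of $\G_j$ and of $\pa D_{b,j}\se\ov{\G_j}$ form an open dense subset of it. In a small cylinder about any of these points, scatterer $j$ has a type different from $1$.

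If $O\ne O_2$, there is a point $x_0\in O_2\cap\pa O$, and necessarily $x_0\in\pa O_1$. Take a small cylinder $N\subset O_2$ about $x_0$. Its side $N^+=N\cap O_1$ is connected and meets $O$, so it lies in $O$. After moving $x_0$ along the graph and shrinking $N$, the first scatterer has a type $\alpha_1\ne1$ in $N$. The second has type $1$. This contradicts Lemma \ref{lem:bdry}. So $O=O_2$, and by symmetry $O=O_1$.

Step 2. Suppose that there are no interfaces. Then $\Om_1=O=\Om_2$, so $D_{b,1}=D_{b,2}=:D_b$ and $n_1=n_2$. Let $\varphi\in C_c^\infty(B)$ with $\supp\varphi\cap\pa D_b\subset\G_1$. Then $\varphi\in\cV_1$, and the formula for $\fa_1(\varphi,\cdot)$ defines a functional $f\in H^1(O)^*$. By (\ref{dens}), $R_2f=R_1f=\varphi$. In particular $\varphi\in\cV_2$. Since $\varphi$ is arbitrary, $\G_1\se\G_2$ has measure zero.

For a second such function $\varphi'$ we get $\fa_2(\varphi,\varphi')=\fa_1(\varphi,\varphi')$, that is,
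\[
\int_{\G_1\cap\G_2}(\beta_1-\beta_2)\varphi\varphi'=0.
\]
So $\beta_1=\beta_2$ a.e.\ on $\G_1$. Exchanging the scatterers completes this case.

Step 3. Suppose that there are interfaces, say $\Sigma_1\ne\emptyset$. Since $\Om_1$ is connected, $\pa O$ contains an interface $\gamma$ of the first scatterer. Let $\alpha\in(0,\infty)$ be the value of $a_1$ on its inner side. By Step 1 and Lemma \ref{lem:bdry}, $\gamma$ is also an interface of the second scatterer, with the same inner value $\alpha$.

Let $D_0$ be the bounded component of $\R^3\se\gamma$. Define $a_j'=a_j/\alpha$ in $D_0$ and $a_j'=a_j$ elsewhere, and leave the other data unchanged. This gives two scatterers for which $\gamma$ is no longer an interface. We claim that their solution operators $R_1',R_2'$ agree on $X$.

Let $f\in L^2_{\rm comp}(X)$ and $u=R_1'f$. The normal derivative $\pa_\nu u\in H^{-1/2}(\gamma)$ is the same from both sides, where $\nu$ points out of $D_0$. Green's formula in $D_0\se\ov{D_{b,1}}$ gives $u=R_1\tilde f$, with
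\[
\tilde f(w)=\int fw+(\alpha-1)\langle\pa_\nu u,w\rangle_\gamma.
\]
This is a bounded functional of $w|_O\in H^1(O)$. By (\ref{dens}), $v=R_2\tilde f$ equals $u$ in $O$. The jump relation for $v$ on $\gamma$ is
\[
\alpha\,\pa_\nu v|_{\rm in}-\pa_\nu v|_{\rm out}=(\alpha-1)\pa_\nu u.
\]
Since $\pa_\nu v|_{\rm out}=\pa_\nu u$, we get $\pa_\nu v|_{\rm in}=\pa_\nu v|_{\rm out}$. Dividing $a_2$ by a constant in $D_0$ changes none of the equations or boundary conditions inside $D_0$. Therefore $v=R_2'f$, and the claim follows.

By the induction hypothesis the two new scatterers coincide. Hence so do the original ones.
\end{proof}

\begin{corollary}\label{cor:model}
For the problem (\ref{m1})--(\ref{m5}), the far-field pattern at one fixed $k>0$ determines $\lambda$, the refractive index $n$, the embedded objects $D_b$ and the boundary condition on $\pa D_b$. If $\lambda\ne1$, it also determines $D$.
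\end{corollary}

\begin{proof}
Theorem \ref{thm:main} determines $D_b$, the boundary condition, $n$ and $a$. If $a\equiv1$, then $\lambda=1$. Otherwise $\lambda$ is the value of $a$ different from $1$, and $D$ is the interior of the closure of $D_b\cup\{a=\lambda\}$.
\end{proof}

\begin{remark}
(i) Let $\lambda=1$ and let $\R^3\se\ov D$ be connected. If $\pa D\subset\supp(n-1)$, then $\R^3\se\ov D$ is the unbounded component of the complement of $\ov{D_b}\cup\supp(n-1)$. So $D$ is determined as well. This condition is weaker than the lower bound on $|n-1|$ in \cite{YZZ}.

(ii) The connectedness of $\R^3\se\ov{D_b}$ cannot be dropped, because the incident wave does not reach a cavity enclosed by an impenetrable object.

(iii) The paper \cite{YZZ} also determines $D$ for the Maxwell equations. We have not treated the recovery of the contents in that case. The proof above uses that the unknown coefficient is of order zero between the interfaces, and it does not apply to a merely bounded permittivity.
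\end{remark}

\begin{thebibliography}{99}
\small
\bibitem{ARRV} G. Alessandrini, L. Rondi, E. Rosset and S. Vessella, The stability for the Cauchy problem for elliptic equations, Inverse Problems 25 (2009), 123004.
\bibitem{BLU} L. Busch, T. Liimatainen and G. Uhlmann, Density of products of solutions and the linearized Calder\'on problem in an analytic background, arXiv:2610.19288.
\bibitem{CLLT} C. I. C\^arstea, T. Liimatainen, Y.-H. Lin and W. Trad, The conformal Poisson embedding method for the anisotropic Calder\'on problem with a potential, arXiv:2610.13592.
\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, Determining Schr\"odinger potentials on Riemannian manifolds, arXiv:2609.18711.
\bibitem{CK} D. Colton and R. Kress, Inverse Acoustic and Electromagnetic Scattering Theory, 3rd ed., Springer, 2013.
\bibitem{DKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand and G. Uhlmann, On the linearized local Calder\'on problem, Math. Res. Lett. 16 (2009), 955--970.
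\bibitem{GK} V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively curved $n$-manifolds, Proc. Sympos. Pure Math. 36 (1980), 153--180.
\bibitem{IUY} O. Imanuvilov, G. Uhlmann and M. Yamamoto, The Calder\'on problem with partial data in two dimensions, J. Amer. Math. Soc. 23 (2010), 655--691.
\bibitem{I90} V. Isakov, On uniqueness in the inverse transmission scattering problem, Comm. Partial Differential Equations 15 (1990), 1565--1587.
\bibitem{I07} V. Isakov, On uniqueness in the inverse conductivity problem with local data, Inverse Probl. Imaging 1 (2007), 95--105.
\bibitem{KS} C. Kenig and M. Salo, The Calder\'on problem with partial data on manifolds and applications, Anal. PDE 6 (2013), 2003--2048.
\bibitem{KSU} C. Kenig, J. Sj\"ostrand and G. Uhlmann, The Calder\'on problem with partial data, Ann. of Math. 165 (2007), 567--591.
\bibitem{KK} A. Kirsch and R. Kress, Uniqueness in inverse obstacle scattering, Inverse Problems 9 (1993), 285--299.
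\bibitem{KP} A. Kirsch and L. P\"aiv\"arinta, On recovering obstacles inside inhomogeneities, Math. Methods Appl. Sci. 21 (1998), 619--651.
\bibitem{KV} R. Kohn and M. Vogelius, Determining conductivity by boundary measurements, Comm. Pure Appl. Math. 37 (1984), 289--298.
\bibitem{LLS} M. Lassas, T. Liimatainen and M. Salo, The Poisson embedding approach to the Calder\'on problem, Math. Ann. 377 (2020), 19--67.
\bibitem{LRL} J. Le Rousseau and G. Lebeau, On Carleman estimates for elliptic and parabolic operators, ESAIM Control Optim. Calc. Var. 18 (2012), 712--747.
\bibitem{Liu} H. Liu, Recovery of inhomogeneities and buried obstacles, arXiv:0804.0938.
\bibitem{LL} H. Liu and X. Liu, Recovery of an embedded obstacle and its surrounding medium by formally-determined scattering data, arXiv:1610.05836.
\bibitem{Na} A. Nachman, Reconstructions from boundary measurements, Ann. of Math. 128 (1988), 531--576.
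\bibitem{No} R. G. Novikov, Multidimensional inverse spectral problem for the equation $-\Delta\psi+(v(x)-Eu(x))\psi=0$, Funct. Anal. Appl. 22 (1988), 263--272.
\bibitem{OA} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, github.com/openai/math.
\bibitem{PS} G. Paternain and M. Salo, Carleman estimates for geodesic X-ray transforms, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023), 1339--1379.
\bibitem{RS} A. R\"uland and M. Salo, Quantitative Runge approximation and inverse problems, Int. Math. Res. Not. (2019), 6216--6234.
\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987), 153--169.
\bibitem{UW} G. Uhlmann and Y. Wang, The partial data Calder\'on problem in dimension three, arXiv:2606.10247.
\bibitem{YZZ} J. Yang, B. Zhang and H. Zhang, Uniqueness in inverse acoustic and electromagnetic scattering by penetrable obstacles with embedded objects, arXiv:1305.0917.
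\end{thebibliography}

\end{document}
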